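\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}

\begin{document}

\title{A holomorphic bijection of Hilbert space with a discontinuous inverse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a continuous polynomial of degree two which maps $\ell_2$ bijectively onto itself and whose inverse is nowhere continuous. We also show that there is an infinite dimensional space $C(K)$ in which every injective holomorphic map is biholomorphic onto an open set.
\end{abstract}

\maketitle

\section{Introduction}

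By Banach's theorem, a continuous linear bijection between Banach spaces has a continuous inverse. By the theorem of Clements and Osgood, an injective holomorphic map from an open subset of $\C^n$ into $\C^n$ has an invertible derivative at every point, and so has an open range and a holomorphic inverse (see \cite{rosay}). An old problem of infinite dimensional holomorphy asks for a common extension of these results: if $F$ is a holomorphic bijection between open subsets of complex Banach spaces, must $F^{-1}$ be holomorphic? Injective holomorphic maps with pathological inverses were found by Suffridge \cite{suffridge} and by Heath and Suffridge \cite{heath}, but the problem requires the range to be open, and to our knowledge it has remained unsolved. For background see \cite{dineen, mujica}. We show that the answer is negative, already for quadratic maps of the separable Hilbert space.

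\begin{theorem}\label{main}
There is a continuous polynomial $P:\ell_2\to\ell_2$ of degree two which is a bijection and whose inverse is unbounded on every nonempty open set. This holds for both real and complex scalars.
\end{theorem}

It is natural to ask next whether the theorem of Clements and Osgood fails in every infinite dimensional Banach space. It does not.

\begin{theorem}\label{second}
There is an infinite compact space $K$ such that, for the complex space $X=C(K)$, every injective holomorphic map from an open subset of $X$ into $X$ has an open range and a holomorphic inverse.
\end{theorem}

Theorem \ref{second} grows out of the work of Avil\'es and Koszmider \cite{AK}, who built a space $C(K)$ on which all injective operators are surjective. We use their space, and we carry their two devices, almost $P$-spaces and separation by submorphisms, from operators over to polynomials. The construction for Theorem \ref{main} resembles theirs in outline. Generators are added one at a time according to a list of tasks, each step makes a promise which all later steps must keep, and the work is done by infinite sums indexed by almost disjoint sets. Here the almost disjoint sets are the branches of a tree, and a promise says that a given ball will never meet a given part of the range of $P$.

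Three known ideas enter the proof of Theorem \ref{main}. The sums along branches form a closed set defined by quadratic equations, as in the representations of metric spaces as Banach analytic sets due to Douady \cite{douady} and Pestov \cite{pestov}. This set is mapped bijectively onto the otherwise missing values by means of a Lusin scheme, as in \cite[Theorem 7.9]{kechris}. Injectivity is checked with the midpoint identity familiar from the quadratic case of the Jacobian problem \cite{BCW}.

The following standard observation shows that the difficulty lies at the points where the derivative is not Fredholm of index zero.

\begin{proposition}\label{fredholm}
Let $F$ be an injective holomorphic map from an open subset of a complex Banach space $X$ into $X$. If $F'(x)$ is Fredholm of index zero, then it is invertible.
\end{proposition}

\begin{proof}
We may assume that $x=0$ and $F(0)=0$. Write $X=N\oplus X_1=C\oplus R$, where $N$ is the kernel and $R$ is the range of $F'(0)$. The implicit function theorem gives a holomorphic $\psi$ from a neighbourhood of $0$ in $N$ into $X_1$ such that $\psi(0)=0$ and $G(u)=F(u+\psi(u))\in C$. The map $G$ is injective, and $G'(0)$ takes values in $C\cap R=\{0\}$. Since $\dim N=\dim C<\infty$, the theorem of Clements and Osgood gives $N=\{0\}$.
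\end{proof}

Theorem \ref{main} is proved in Sections \ref{trees}--\ref{construction}, and Theorem \ref{second} in Sections \ref{polynomials} and \ref{holomorphic}. Polynomials are always continuous and need not be homogeneous.

\section{Labelled trees and quadratic maps}\label{trees}

Let $\K$ be $\R$ or $\C$, and let $E=\ell_2$ have the orthonormal basis $u_1,u_2,\dots$. Put $E_0=\{0\}$ and $E_m=\operatorname{span}\{u_1,\dots,u_m\}$. Our polynomial will take its values in the separable Hilbert space
$$Y=(\K\oplus E_1\oplus E_2\oplus\cdots)_{\ell_2}.$$
We number its summands $0,1,2,\dots$ and call them blocks. Let $J_m:E_m\to Y$ be the embedding onto the $m$-th block, and let $Y_m$ be the sum of the blocks $0,\dots,m$. Note that $\dim Y_m>\dim E_m$ for every $m\geq0$. For $x\in E$ we write $x_m$ for the $m$-th coordinate, $x^{\le m}$ for the orthogonal projection onto $E_m$, and $x^{>m}=x-x^{\le m}$. For $y\in Y$ we define $y^{\le m}$ and $y^{>m}$ in the same way, using $Y_m$.

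\begin{definition}
A labelled tree consists of a parent $m^-\in\{0,\dots,m-1\}$ and a label $y_m\in Y_{m-1}$ for every $m\ge1$, such that
\begin{equation}\label{close}
\|y_m-y_{m^-}\|\le4^{-|m|}\quad\text{whenever }|m|\ge2.
\end{equation}
Here the depth $|m|$ is defined by $|0|=0$ and $|m|=|m^-|+1$.
\end{definition}

Fix a labelled tree and put $y_0=0$, $e_0=0$. For $m\ge1$ let $\eta_m=m+\|y_m\|$ if $|m|=1$, and $\eta_m=2^{-|m|}$ otherwise. Define
$$e_m=e_{m^-}+\eta_mu_m,\qquad v_m=\frac{y_m-y_{m^-}}{\eta_m^2},\qquad w_m=\frac1{1+\|e_m\|},$$
$$\rho_m(x)=w_m(x^{\le m}-e_m)\in E_m\qquad(x\in E).$$
Then $v_m\in Y_{m-1}$, $\|v_m\|\le1$ and $\|\rho_m(x)\|\le1+\|x\|$. Hence the formula
\begin{equation}\label{defP}
P(x)=\sum_{m\ge1}x_m^2v_m+\sum_{m\ge1}x_mJ_m\rho_m(x)
\end{equation}
defines a polynomial $P:E\to Y$ of degree two. It maps $E_m$ into $Y_m$, and its restriction to $E_m$ depends only on the parents and labels of $1,\dots,m$.

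We count $m$ among its own ancestors. The $j$-th coordinate of $e_m$ is $\eta_j$ if $j$ is an ancestor of $m$, and is $0$ otherwise. In the first case $\rho_j(e_m)=0$. So for $x=e_m$ the second sum in \eqref{defP} vanishes and the first one telescopes, which gives
\begin{equation}\label{nodes}
P(e_m)=y_m.
\end{equation}
If $j$ is an ancestor of $m$ and $|j|\ge1$, then
\begin{equation}\label{tail}
\|e_m-e_j\|\le2^{-|j|}.
\end{equation}
A branch is an infinite sequence $(m_d)_{d\geq0}$ with $m_0=0$ and $m_{d+1}^-=m_d$. By \eqref{tail} the limit $\lim_de_{m_d}$ exists for every branch. We denote the set of all these limits by $Z$.

\begin{lemma}\label{lines}
Let $z,h\in E$, where $h$ may be zero. If $z+\K h$ is disjoint from $Z$, then there is $c>0$ such that $\|\rho_m(z+th)\|\ge c$ for all sufficiently large $m$ and all $t\in\K$.
\end{lemma}

\begin{proof}
Otherwise $\rho_{n_i}(z+t_ih)\to0$ for some $n_1<n_2<\cdots$ and some $t_i\in\K$. If $h=0$ we take $t_i=0$. After passing to a subsequence there are two cases.

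Suppose that $\|e_{n_i}\|\to\infty$, and let $r_i$ be the ancestor of $n_i$ of depth one. By \eqref{tail}, $r_i\to\infty$ and $w_{n_i}e_{n_i}-u_{r_i}\to0$. Thus $s_ih^{\le n_i}-u_{r_i}\to0$, where $s_i=w_{n_i}t_i$. It follows that $(s_i)$ is bounded and $s_ih_{r_i}\to1$. This is impossible, as $h_{r_i}\to0$.

Suppose that $(e_{n_i})$ is bounded. Then $(z+t_ih)^{\le n_i}-e_{n_i}\to0$, so $(t_i)$ is bounded, and we may assume that $e_{n_i}\to z+th$ for some $t$. We claim that for each $d$ all but finitely many $n_i$ have the same ancestor $m_d$ of depth $d$. If this holds for $d-1$, then almost all $n_i$ have depth at least $d$, because they are distinct. If $n$ and $n'$ have different ancestors of depth $d$, then $\|e_n-e_{n'}\|\ge2^{-d}$. As $(e_{n_i})$ is Cauchy, the claim holds for $d$. Now $(m_d)$ is a branch, and \eqref{tail} gives $z+th=\lim_de_{m_d}\in Z$, a contradiction.
\end{proof}

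\begin{proposition}\label{injective}
Suppose that
\begin{enumerate}
\item $y_m\notin P(E_{m-1})$ for every $m\ge1$;
\item $P(x)\ne P(x')$ whenever $x\in Z$ and $x'\in E\setminus\{x\}$.
\end{enumerate}
Then $P$ is injective.
\end{proposition}

\begin{proof}
Since $P$ has degree two, $P(z+th)-P(z-th)=2tP'(z)h$. So if $P$ is not injective, there are $z\in E$ and $h\ne0$ such that $P'(z)h=0$ and
\begin{equation}\label{mirror}
P(z+th)=P(z-th)\quad\text{for all }t\in\K.
\end{equation}
Differentiating \eqref{defP} we obtain
$$0=P'(z)h=2\sum_mz_mh_mv_m+\sum_mJ_mR_m,\qquad R_m=h_m\rho_m(z)+w_mz_mh^{\le m}.$$
The vectors $v_m$ with $m\le L$ vanish on the blocks $L,L+1,\dots$. Projecting onto these blocks we get, for every $L\ge1$,
\begin{equation}\label{key}
\Big(\sum_{m\ge L}\|R_m\|^2\Big)^{1/2}\le2\|z^{>L}\|\,\|h^{>L}\|.
\end{equation}

\noindent{\bf Case 1.} $z\in Z$.

Let $m$ belong to the branch that defines $z$, with $|m|\ge2$. Then $\rho_m(z)=0$, $z_m=\eta_m$, $\|z^{>m}\|\le\eta_m$ and $w_m\ge1/(1+\|z\|)$. So \eqref{key} with $L=m$ gives
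$$\|h^{\le m}\|\le2(1+\|z\|)\|h^{>m}\|.$$
Letting $m\to\infty$ along the branch we get $h=0$, a contradiction.

\noindent{\bf Case 2.} $z+th\in Z$ for some $t\ne0$.

Then \eqref{mirror} contradicts (2).

\noindent{\bf Case 3.} The line $z+\K h$ is disjoint from $Z$.

If $h_m\ne0$, then
\begin{equation}\label{Rm}
R_m=h_m\,\rho_m\Big(z+\frac{z_m}{h_m}h\Big).
\end{equation}
So by Lemma \ref{lines} we have $\|R_m\|\ge c|h_m|$ for all large $m$. Now \eqref{key} gives $c\|h^{>L}\|\le2\|z^{>L}\|\|h^{>L}\|$ for large $L$, and therefore $h$ has finite support.

Let $n$ be the largest index with $h_n\ne0$. By \eqref{key}, $R_m=0$ for all $m\ge n$. For $m>n$ this says that $w_mz_mh=0$, so $z\in E_n$. For $m=n$ it says, by \eqref{Rm}, that $z+th=e_n$, where $t=z_n/h_n$. But then $z-th\in E_{n-1}$, and $P(z-th)=y_n$ by \eqref{mirror} and \eqref{nodes}. This contradicts (1).
\end{proof}

\section{Recognizing the range at finite stages}

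We want $P$ to map $Z$ bijectively onto $Y\setminus P(E\setminus Z)$. This set depends on the whole labelled tree, while the labels have to be chosen one at a time. So we need statements about the range which can be checked at a finite stage and which remain true however the tree is continued.

Enumerate all pairs of positive integers as $(k_d,l_d)_{d\ge1}$. Let $D_d$ be the set of all $x\in E$ such that
$$\|x\|\le k_d,\qquad\|x^{>l_d}\|\le\frac1{2k_d},\qquad\|\rho_m(x)\|\ge\frac1{k_d}\ \text{ for all }m>l_d.$$
Lemma \ref{lines} with $h=0$ gives
\begin{equation}\label{cover}
E\setminus Z\subseteq\bigcup_{d\ge1}D_d.
\end{equation}
For $M\ge l_d$ let $D_d^M$ be the compact set of all $x\in E_M$ which satisfy the same conditions, with the third one required only for $l_d<m\le M$. Put
$$N_d^M=\{y\in Y:\ \|y-P(x)\|\le2\|y^{>M}\|\text{ for some }x\in D_d^M\}.$$
This set is closed, and it depends only on the parents and labels of $1,\dots,M$.

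\begin{lemma}\label{promise}
For every labelled tree and every $d\ge1$,
$$P(D_d)\subseteq\bigcap_{M\ge l_d}N_d^M\subseteq P(E).$$
\end{lemma}

\begin{proof}
Write $k=k_d$. If $x$ belongs to $D_d$ or to some $D_d^M$, and $L\ge l_d$, then \eqref{defP} gives
\begin{equation}\label{lower}
\|P(x)^{>L}\|\ge\frac1k\|x^{>L}\|-\|x^{>L}\|^2\ge\frac1{2k}\|x^{>L}\|.
\end{equation}
Let $x\in D_d$, $y=P(x)$ and $M\ge l_d$. Then $x^{\le M}\in D_d^M$, and
$$\|y^{\le M}-P(x^{\le M})\|=\Big\|\Big(\sum_{m>M}x_m^2v_m\Big)^{\le M}\Big\|\le\|x^{>M}\|^2\le\frac1{2k}\|x^{>M}\|\le\|y^{>M}\|.$$
Hence $y\in N_d^M$, which proves the first inclusion.

If $y\in N_d^M$ for all $M\ge l_d$, then there are $x(M)\in D_d^M$ with $P(x(M))\to y$. A convergent sequence has uniformly small tails, so \eqref{lower} shows that
$$\lim_{L\to\infty}\sup_M\|x(M)^{>L}\|=0.$$
The sequence $(x(M))$ is also bounded, so it has a cluster point $x$ in norm, and $P(x)=y$.
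\end{proof}

\section{The construction}\label{construction}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a countable dense subset of $\bigcup_nY_n$. Let $\mathcal B$ be the family of closed balls of $Y$ with centres in this set and with positive rational radii. If the centre of $B\in\mathcal B$ lies in $Y_{m-1}$, then
\begin{equation}\label{room}
(B\cap Y_{m-1})\setminus P(E_{m-1})\ne\emptyset,
\end{equation}
because $\dim E_{m-1}<\dim Y_{m-1}$ and so $P(E_{m-1})$ has measure zero in $Y_{m-1}$.

A task is a triple $(j,B,M)$ with $j\ge0$, $B\in\mathcal B$ and $M\ge1$. Assign tasks to the even stages $m\geq2$ so that each task occurs infinitely often. Assign balls from $\mathcal B$ to the odd stages so that each ball occurs infinitely often.

At stage $m$ we define $m^-$, $y_m$, closed sets $C_m\subseteq B_m$ and an open set $O_m$. We write $S_m=C_m\cap O_m$, and we start with $C_0=O_0=Y$. Suppose that $m$ is even and carries the task $(j,B,M)$. We say that $m$ is active if $j<m$ and the following hold, where $d=|j|+1$:
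\begin{enumerate}
\item[(a)] the centre of $B$ lies in $Y_{m-1}$, and its radius is at most $4^{-d-2}$;
\item[(b)] $B\subseteq O_j$;
\item[(c)] $l_d\le M<m$ and $B\cap N_d^M=\emptyset$;
\item[(d)] $B\cap C_j$ is not covered by the sets $B_i$ with $1\le i<m$ and $i^-=j$.
\end{enumerate}
If $m$ is active, we put
$$m^-=j,\qquad B_m=B,\qquad C_m=B\cap C_j,\qquad O_m=Y\setminus\bigcup\{B_i:1\le i<m,\ i^-=j\},$$
and we choose $y_m$ in the set \eqref{room}.

At all other stages we put $m^-=0$ and $B_m=C_m=O_m=\emptyset$, and we choose $y_m\in Y_{m-1}\setminus P(E_{m-1})$. If $m$ is odd and the ball assigned to $m$ has its centre in $Y_{m-1}$, we choose $y_m$ in that ball.

By (b), an inactive $m\geq1$ never becomes a parent. If $|m|=d\ge2$, then $B_m$ meets $B_{m^-}$ by (d), so
$$\|y_m-y_{m^-}\|\le2\cdot4^{-d-2}+2\cdot4^{-d-1}\le4^{-d}.$$
Thus \eqref{close} holds and we obtain a labelled tree. It satisfies condition (1) of Proposition \ref{injective}.

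For active $m$ we have $\emptyset\ne S_m\subseteq C_m\subseteq S_{m^-}$, by (b) and (d). Different children of the same parent have disjoint sets $S_m$. So along a branch $(m_d)$ the sets $C_{m_d}$ are nonempty, closed and decreasing, with diameters tending to zero. Their only common point lies in every $S_{m_d}$, and it is the limit of the labels $y_{m_d}$. By \eqref{nodes},
\begin{equation}\label{branch}
\bigcap_dS_{m_d}=\Big\{P\big(\lim_de_{m_d}\big)\Big\}.
\end{equation}

\emph{$P$ is injective.} By \eqref{branch} and the disjointness just noted, $P$ is injective on $Z$. Let $x\in Z$ be defined by the branch $(m_d)$, and let $x'\notin Z$. By \eqref{cover}, $x'\in D_d$ for some $d$. Condition (c) at stage $m_d$ and Lemma \ref{promise} show that $B_{m_d}$ is disjoint from $P(D_d)$. As $P(x)\in B_{m_d}$, we get $P(x)\ne P(x')$. So Proposition \ref{injective} applies.

\emph{$P$ is surjective.} Suppose that $y\notin P(E)$. We show that if $y\in S_j$, then $y\in S_m$ for some child $m$ of $j$. Let $d=|j|+1$. By Lemma \ref{promise} there is $M\ge l_d$ with $y\notin N_d^M$. Choose $B\in\mathcal B$ of radius at most $4^{-d-2}$ such that $y\in B\subseteq O_j\setminus N_d^M$. At every sufficiently late stage which carries the task $(j,B,M)$, conditions (a)--(c) hold. Fix such a stage. Either it is active, or (d) fails, and in both cases $y\in B_m$ for some child $m$ of $j$. For the least such $m$ we have $y\in S_m$.

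Since $y\in S_0$, we obtain in this way a branch $(m_d)$ with $y\in S_{m_d}$ for all $d$. Then \eqref{branch} gives $y\in P(Z)$, a contradiction.

\emph{$P^{-1}$ is unbounded on every nonempty open set.} Such a set contains $y_m$ for infinitely many odd $m$, and for these $\|P^{-1}(y_m)\|=\|e_m\|\ge m$.

It remains to identify $Y$ with $\ell_2$.
\end{proof}

Adding the identity on a complement, we obtain:

\begin{corollary}
Every Banach space which contains a complemented copy of $\ell_2$, for instance $L_p[0,1]$ with $1<p<\infty$, admits a polynomial bijection of degree two onto itself whose inverse is nowhere continuous.
\end{corollary}

\section{Polynomials and separation by submorphisms}\label{polynomials}

The notation of the previous sections is no longer in force. We identify $k\in\N$ with $\{0,\dots,k-1\}$. From now on $K$ is the space given by the following result, which combines \cite[Theorems 3.1 and 4.1]{AK} with the description of weak multipliers in \cite[Theorem 2.2]{few}.

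\begin{theorem}[Avil\'es and Koszmider]
There is an infinite, compact, Hausdorff, totally disconnected space $K$ with the following properties.
\begin{enumerate}
\item[(A1)] Every nonempty $G_\delta$ subset of $K$ has nonempty interior.
\item[(A2)] For every disjoint sequence $(a_n)$ of nonempty clopen sets there are a subalgebra $\mathcal P$ of $\mathcal P(\N)$ containing the finite sets and a map $\phi$ from $\mathcal P$ to the clopen sets, preserving $\emptyset$, $\cup$ and $\cap$, with $\phi(\{n\})=a_n$, such that the following holds. If $\sigma\subseteq\N$ is infinite and $(c_n)_{n\in\sigma}$ are disjoint nonempty clopen sets which miss all the $a_m$, then for some $\tau\in\mathcal P$ with $\tau\subseteq\sigma$ no clopen set contains $\bigcup_{n\in\tau}c_n$ and misses $\bigcup_{n\in\sigma\setminus\tau}c_n$.
\item[(A3)] For every operator $T$ on the real space $C(K)$, the adjoint $T^*$ is the sum of a weakly compact operator and the multiplication by a bounded Borel function with at most countably many points of discontinuity.
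\end{enumerate}
\end{theorem}

In (A2) both $\tau$ and $\sigma\setminus\tau$ are necessarily infinite. Let $X$ be the complex space $C(K)$. Applying (A3) to real and imaginary parts, we see that it holds for operators on $X$ as well.

We shall use the theorem of Pe\l czy\'nski and Ryan \cite{pelczynski, ryan} that a scalar polynomial on a space with the Dunford--Pettis property, in particular on $X$, maps weakly Cauchy sequences to convergent ones.

\begin{lemma}\label{weak}
Let $p$ be a scalar polynomial on $X$. Let $(f_i)$ be a bounded sequence in the span of the characteristic functions of a disjoint sequence of clopen sets, and let $(h_i)$ be a bounded sequence in $X$ which tends to $0$ pointwise. Then $p(f_i+h_i)-p(f_i)\to0$.
\end{lemma}

\begin{proof}
The span embeds in $c_0$, so after passing to a subsequence we may assume that $(f_i)$ is weakly Cauchy. As $(h_i)$ is weakly null, the sequence $f_1,f_1+h_1,f_2,f_2+h_2,\dots$ is weakly Cauchy too.
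\end{proof}

\begin{lemma}\label{ad}
Let $\mathcal P$ and $\phi$ be as in {\rm(A2)}, let $\mathcal T\subseteq\mathcal P$ be an almost disjoint family of infinite sets, and let $p$ be a scalar polynomial on $X$. Then
$$p(1_{\phi(\tau)})=\lim_kp(1_{\phi(\tau\cap k)})$$
for all but countably many $\tau\in\mathcal T$.
\end{lemma}

\begin{proof}
Otherwise there are $\delta>0$, distinct $\tau_1,\tau_2,\ldots\in\mathcal T$ and $k_i\in\N$ such that the sets $\tau_i\setminus k_i$ are disjoint and $|p(1_{\phi(\tau_i)})-p(1_{\phi(\tau_i\cap k_i)})|>\delta$. This contradicts Lemma \ref{weak} for $f_i=1_{\phi(\tau_i\cap k_i)}$ and $h_i=1_{\phi(\tau_i\setminus k_i)}$.
\end{proof}

The next result is our polynomial substitute for \cite[Theorem 3.1]{AK}. The last step of its proof follows the argument given there.

\begin{proposition}\label{local}
Let $P:X\to X$ be a polynomial and let $(a_n)$ be a disjoint sequence of clopen sets. Let $b_n\subseteq a_n$ be clopen and let $y_n\in K\setminus(a_n\setminus b_n)$. Then
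$$P(1_{a_n})(y_n)-P(1_{b_n})(y_n)\to0.$$
\end{proposition}

\begin{proof}
Put $d_n=a_n\setminus b_n$ and $p_n(f)=P(f)(y_n)$. If the conclusion fails, we may assume that for some $\varepsilon>0$ and all $n$
\begin{equation}\label{gap}
|p_n(1_{a_n})-p_n(1_{b_n})|\ge5\varepsilon.
\end{equation}
In particular $d_n\ne\emptyset$. Passing to a further subsequence, we may assume that the $b_n$ are all empty or all nonempty. Each $y_n$ lies in at most one $d_m$, and not in $d_n$, so by Ramsey's theorem we may also assume that $y_n\notin d_m$ for all $m,n$. For finite $s\subseteq\N$ write $d(s)=\bigcup_{m\in s}d_m$.

\noindent{\bf Step 1.} For $I\subseteq\N$ let $S(I)$ be the set of finite sums $\sum_{m\in I}g_m$ with $g_m\in\{0,1_{a_m},1_{b_m}\}$. We find an infinite $M\subseteq\N$ such that
\begin{equation}\label{select}
|p_n(f+g)-p_n(g)|\le\varepsilon\quad\text{for }n\in M,\ f\in S(M\setminus\{n\}),\ g\in\{1_{a_n},1_{b_n}\}.
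\end{equation}
By Lemma \ref{weak}, for each scalar polynomial $p$ there is $N(p)$ such that $|p(f+h)-p(f)|\le\varepsilon/4$ whenever $f\in S(\N)$ and $h\in S(\N\setminus N(p))$. Fix a free ultrafilter $\mathcal U$ on $\N$. The functions
$$q_a(f)=\lim_{n\to\mathcal U}p_n(f+1_{a_n}),\qquad q_b(f)=\lim_{n\to\mathcal U}p_n(f+1_{b_n})$$
are scalar polynomials on $X$. Choose $n_1<n_2<\cdots$ above $N(q_a)$ and $N(q_b)$ so that $n_{i+1}>N(p_{n_i})$ and
$$|p_{n_i}(f+1_{a_{n_i}})-q_a(f)|\le\varepsilon/4,\qquad|p_{n_i}(f+1_{b_{n_i}})-q_b(f)|\le\varepsilon/4$$
for all $f$ in the finite set $S(\{n_1,\dots,n_{i-1}\})$. Let $M=\{n_1,n_2,\dots\}$. Given $n,f,g$ as in \eqref{select}, let $f'$ be the part of $f$ with indices below $n$, and let $q$ be $q_a$ or $q_b$ according to $g$. Consecutive terms of the list
$$p_n(f+g),\quad p_n(f'+g),\quad q(f'),\quad q(0),\quad p_n(g)$$
differ by at most $\varepsilon/4$. This proves \eqref{select}.

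\noindent{\bf Step 2.} We find an infinite $\rho\subseteq M$ and a polynomial $Q:X\to X$ such that for all finite $s\subseteq\rho$ and all $n\in\rho$
\begin{equation}\label{Q}
|Q(1_{d(s)})(y_n)|\ge3\varepsilon\ \text{ if }n\in s,\qquad|Q(1_{d(s)})(y_n)|\le2\varepsilon\ \text{ if }n\notin s.
\end{equation}
If the $b_n$ are empty, put $\rho=M$ and $f_0=0$. Otherwise take $\mathcal P'$ and $\phi'$ from (A2) for the sequence $(b_n)$. Using (A2) with $c_n=d_n$, we see that every infinite subset of $M$ contains an infinite member of $\mathcal P'$. So $\mathcal P'$ contains an uncountable almost disjoint family of infinite subsets of $M$. Apply Lemma \ref{ad} to the countably many polynomials $f\mapsto p_n(f+1_{d(s)})$. We get a member $\rho$ of this family such that $f_0=1_{\phi'(\rho)}$ satisfies
$$p_n(f_0+1_{d(s)})=\lim_kp_n(1_{\phi'(\rho\cap k)}+1_{d(s)})$$
for all $n$ and all finite $s$.

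In either case \eqref{select} shows that, for $n\in\rho$ and finite $s\subseteq\rho$, the number $p_n(f_0+1_{d(s)})$ is within $\varepsilon$ of $p_n(1_{a_n})$ if $n\in s$, and within $\varepsilon$ of $p_n(1_{b_n})$ if $n\notin s$. By \eqref{gap}, the polynomial $Q(f)=P(f_0+f)-P(f_0)$ satisfies \eqref{Q}.

\noindent{\bf Step 3.} By (A1), for each $n\in\rho$ there is a nonempty clopen set $c_n$, disjoint from all the $d_m$, on which every function $Q(1_{d(s)})$ is constant and equal to its value at $y_n$. The sets $c_n$ are disjoint by \eqref{Q}. Take $\mathcal P$ and $\phi$ from (A2) for the sequence $(d_n)$. For $\tau\subseteq\rho$ and $n\in\rho$ put
$$\lambda_n(\tau)=\lim_kQ(1_{d(\tau\cap k)})(y_n).$$
The limit exists because the sequence $(1_{d(\tau\cap k)})_k$ is weakly Cauchy. Its modulus is at least $3\varepsilon$ if $n\in\tau$, and at most $2\varepsilon$ otherwise.

Let $\sigma\subseteq\rho$ be infinite, let $c_n'\subseteq c_n$ be nonempty and clopen for $n\in\sigma$, and let $\tau\subseteq\sigma$ be given by (A2) for these sets. The function $Q(1_{\phi(\tau)})$ cannot be equal to $\lambda_n(\tau)$ on $c_n'$ for every $n\in\sigma$. Indeed, some clopen set contains $\{|Q(1_{\phi(\tau)})|\ge3\varepsilon\}$ and misses $\{|Q(1_{\phi(\tau)})|\le2\varepsilon\}$, and it would contradict the choice of $\tau$. So for some $n\in\sigma$ this function omits the value $\lambda_n(\tau)$ on a nonempty clopen subset of $c_n'$.

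Fix an almost disjoint family $(\sigma_\xi)_{\xi<\omega_1}$ of infinite subsets of $\rho$. We use the preceding paragraph at successor stages, and compactness together with (A1) at limit stages. In this way we construct nonempty clopen sets $c_n^\xi\subseteq c_n$ for $n\in\rho$, decreasing in $\xi$, infinite sets $\tau_\xi\subseteq\sigma_\xi$ in $\mathcal P$, and $n_\xi\in\sigma_\xi$, such that $Q(1_{\phi(\tau_\xi)})$ omits the value $\lambda_{n_\xi}(\tau_\xi)$ on $c_{n_\xi}^{\xi+1}$.

Some $n$ is equal to $n_\xi$ for uncountably many $\xi$. Take $y\in\bigcap_{\xi<\omega_1}c_n^\xi$. For all those $\xi$,
$$Q(1_{\phi(\tau_\xi)})(y)\ne\lambda_n(\tau_\xi)=\lim_kQ(1_{\phi(\tau_\xi\cap k)})(y).$$
This contradicts Lemma \ref{ad}.
\end{proof}

\begin{corollary}\label{eigen}
Let $P_1,P_2,\ldots:X\to X$ be polynomials which vanish at $0$, and let $(a_\alpha)_{\alpha<\omega_1}$ be disjoint nonempty clopen sets. Then there are nonempty clopen sets $b_\alpha\subseteq a_\alpha$ such that, for all but countably many $\alpha$, every $P_k(1_{b_\alpha})$ is a scalar multiple of $1_{b_\alpha}$.
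\end{corollary}

\begin{proof}
By (A1), choose $b_\alpha\subseteq a_\alpha$ on which all the functions $P_k(1_{a_\alpha})$ are constant. Fix $k$. Proposition \ref{local} for the pairs $b_\alpha\subseteq a_\alpha$ shows that, for each $\varepsilon>0$, only finitely many $\alpha$ satisfy $\sup_{b_\alpha}|P_k(1_{a_\alpha})-P_k(1_{b_\alpha})|>\varepsilon$. So $P_k(1_{b_\alpha})$ is constant on $b_\alpha$ for all but countably many $\alpha$. The same argument for the pairs $\emptyset\subseteq b_\alpha$ shows that $P_k(1_{b_\alpha})$ vanishes outside $b_\alpha$ for all but countably many $\alpha$.
\end{proof}

\section{Injective holomorphic maps on $C(K)$}\label{holomorphic}

The following dichotomy is implicit in the proof of \cite[Proposition 2.7]{AK}.

\begin{lemma}\label{dichotomy}
Let $T$ be an operator on $X$ which is not Fredholm of index zero. Then there are disjoint nonempty clopen sets $(a_\alpha)_{\alpha<\omega_1}$ such that, whenever $b_\alpha\subseteq a_\alpha$ are clopen, $T1_{b_\alpha}=0$ for all but countably many $\alpha$.
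\end{lemma}

\begin{proof}
Write $T^*=M_g+S$ as in (A3), where $M_g$ is the multiplication by $g$ and $S$ is weakly compact. Suppose that $|g|$ is bounded away from zero outside a finite set. Then $T^*$ is a weakly compact perturbation of an invertible operator. On $X^*$ the square of a weakly compact operator is compact, by the Dunford--Pettis property, so $T^*$ and $T$ are Fredholm of index zero. As this is excluded, there are distinct points $y_n$ with $g(y_n)\to0$.

The space $K$ has no nontrivial convergent sequences. Otherwise some convergent sequence $(z_n)$ would have disjoint clopen neighbourhoods $U_n$. Then (A2) with $a_n=U_{2n}$ and $c_n=U_{2n+1}$ would give a clopen set $\phi(\tau)$ which contains infinitely many $z_n$ and misses infinitely many.

Hence the closure of $\{y_n:n\in\N\}$ is uncountable. So it contains a point $y$, different from all the $y_n$, at which $g$ is continuous. This point is not isolated, and $g$ vanishes on some $G_\delta$ set $G$ containing $y$.

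Take a maximal disjoint family of nonempty clopen subsets of $G\setminus\{y\}$. If it were countable, removing its union from $G$ would leave a $G_\delta$ set containing $y$. By (A1) that set would contain a nonempty clopen set, which can be taken to miss $y$ because $y$ is not isolated. This contradicts maximality. Let the $a_\alpha$ be distinct members of the family.

For clopen $b\subseteq G$ and $z\in K$ we have $T1_b(z)=(S\delta_z)(b)$. The measures $S\delta_z$ form a relatively weakly compact set. By the Dieudonn\'e--Grothendieck theorem, $\|T1_{b_n}\|\to0$ for every disjoint sequence $(b_n)$ of clopen subsets of $G$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Let $F$ be an injective holomorphic map from an open subset of $X$ into $X$. By the inverse function theorem and Proposition \ref{fredholm}, it is enough to show that $F'(x)$ is always Fredholm of index zero. Suppose that this fails at $x$. We may assume that $x=0$ and $F(0)=0$. Let $F=\sum_{k\ge1}P_k$ be the Taylor expansion at $0$.

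Apply Lemma \ref{dichotomy} to $P_1=F'(0)$, and then apply Corollary \ref{eigen} to the resulting sets $a_\alpha$. We obtain a nonempty clopen set $b$ and scalars $\gamma_k$ such that $P_k(1_b)=\gamma_k1_b$ for all $k$, and $\gamma_1=0$. For small $t\in\C$,
$$F(t1_b)=\Big(\sum_{k\ge2}\gamma_kt^k\Big)1_b.$$
A holomorphic function of one variable is not injective near a zero of its derivative. So $F$ is not injective, a contradiction.
\end{proof}

\emph{Remark.} Theorem \ref{main} does not decide whether a holomorphic bijection between open subsets of Banach spaces has a holomorphic inverse when that inverse is assumed to be continuous.

\end{document}
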